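# Coulomb decay is the exact threshold for stability of absolutely continuous spectrum in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a perturbation of size $O(1/x)$ preserves the essential support of the absolutely continuous spectrum of a one-dimensional Schrödinger or Dirac operator, for every uniformly locally integrable background potential. No slower rate of decay has this property. In particular, the Kiselev–Last–Simon conjecture on $L^2$ perturbations is false, even for monotone perturbations of limit-periodic operators. We also show that generalized eigenfunctions are Cesàro bounded almost everywhere on the essential support, and we remove the Szegő condition from the Máté–Nevai–Totik theorem on Christoffel functions.

## 1. Introduction

We consider three half-line operators $\mathcal L_W$, with any self-adjoint boundary condition:

- **(dS)** $u(n+1)+u(n-1)+W(n)u(n)$, with $W$ real and bounded;
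- **(S)** $-u''+Wu$, with $W$ real;
- **(D)** $-JY'+WY$, where $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and $W(x)$ is a real symmetric matrix.

In (S) and (D) we assume throughout that $\sup_x\int_x^{x+1}|W|<\infty$. Let $\Sigma(W)$ be the essential support of the absolutely continuous (a.c.) spectrum. It is defined up to null sets and determines the a.c. part of $\mathcal L_W$ up to unitary equivalence. We ask how fast $V$ must decay to guarantee $\Sigma(W+V)=\Sigma(W)$.

### Previous results

For free or periodic Schrödinger operators, $V\in L^2$ suffices. This is due to Deift–Killip [9] and Killip [13], following Christ–Kiselev [7] and Remling [25]. For oscillating perturbations modelled on the Wigner–von Neumann potential $\sin(2x)/x$, slower decay suffices. See Lukić [19, 20], Lukić–Ong [21] for periodic backgrounds, and Gwaltney [12] for Dirac operators.

Kiselev, Last and Simon [15] conjectured that $V\in L^2$ suffices for *every* background. The conjecture is recorded as open in [8, §1.1]. Breuer–Last [6] proved a version for random perturbations, under a condition on transfer matrices. Last [16] showed that a decaying perturbation of bounded variation can destroy a.c. spectrum. To our knowledge, the only size condition known to suffice for every background is $V\in L^1$, from the Kato–Rosenblum–Birman trace class theory.

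### New results

**Theorem 1.** *In each of (dS), (S), (D), for every $W$ and every $V$ with $|V(x)|\le\lambda/(1+x)$ for some $\lambda$, we have $\Sigma(W+V)=\Sigma(W)$.*

**Theorem 2.** *Let $v:[0,\infty)\to(0,\infty)$ be nonincreasing, with $\limsup_{x\to\infty}xv(x)=\infty$.*

*(a) In each model there are scalar functions $W\to0$ and $V\to0$, with $V$ nonincreasing and $0<V\le v$, such that $\Sigma(W)=\Sigma(0)$ but $\mathcal L_{W+V}$ has no a.c. spectrum. In (dS) and (S), $W\in L^p$ for all $p>2$. In (D), both functions multiply $\operatorname{diag}(1,-1)$.*

*(b) On $\ell^2(\mathbb Z)$ there are a limit-periodic $W$ and a nonincreasing function $V$ of $|n|$, with $0<V(n)\le v(|n|)$, such that $\mathcal L_W$ has purely a.c. spectrum and $\mathcal L_{W+V}$ has purely singular spectrum.*

Thus **a nonincreasing bound $|V|\le v$ guarantees stability for every background if and only if $v=O(1/x)$**, the decay rate of the Wigner–von Neumann potential. The choice $v(x)=\log(e+x)/(e+x)$ disproves the Kiselev–Last–Simon conjecture, with $V\in L^p$ for every $p>1$.

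The proof of Theorem 1 needs a new bound on eigenfunctions. Avila [1] showed that the transfer matrices $T(x,0;E)$ need not be bounded for a.e. $E\in\Sigma(W)$. Last–Simon [17] proved that their Cesàro means have finite $\liminf$. We show that these means are bounded.

**Theorem 3.** *For a.e. $E\in\Sigma(W)$, $\ \sup_{x\ge1}\frac1x\int_0^x\|T(t,0;E)\|^2dt<\infty$.*

The same method applies to orthogonal polynomials. Let $\mu$ be a probability measure with compact support $\mathsf E\subset\mathbb R$ and orthonormal polynomials $p_n$. Its Christoffel function is $\lambda_n=(\sum_{j<n}p_j^2)^{-1}$. The measure is *regular* [27] if the $n$-th root of the leading coefficient of $p_n$ tends to $1/\operatorname{cap}\mathsf E$.

**Theorem 4.** *Let $\mu$ be regular, let $(a,b)\subset\mathsf E$, and let $\rho$ be the density on $(a,b)$ of the equilibrium measure of $\mathsf E$. Then $n\lambda_n(t)\to\mu'(t)/\rho(t)$ for a.e. $t\in(a,b)$.*

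This was known under the additional Szegő condition $\log\mu'\in L^1(a,b)$, by Máté–Nevai–Totik [22] and Totik [30]; see also [10] and the recent account in [5]. Theorem 4 covers, for example, every measure on $[-1,1]$ with $\mu'>0$ a.e.

### Methods

For Theorem 1 we prove an approximate sum rule on a sawtooth domain over a compact subset of $\Sigma(W)$. This combines the idea of Deift–Killip [9] with the classical area integral method [28, Ch. VII]. Comparing Weyl functions of tails of the operator is in the spirit of Bessonov–Denisov [4].

In Theorem 2, the background consists of long arrays of weak, equally spaced scatterers whose reflections cancel. A tiny potential between the scatterers randomizes the phases. The reflections then accumulate, as for sparse potentials [23, 14].

## 2. Preliminaries

Write $y=\operatorname{Im}z$. All three eigenvalue equations have the form
$$Y'=J(zH(x)-Q(x))Y,\qquad x\ge0,$$
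with $H\ge0$ and $Q$ real symmetric:

- In (D), $H=I$ and $Q=W$.
- In (S), $Y=(u,u')^T$, $H=\operatorname{diag}(1,0)$ and $Q=\operatorname{diag}(W,-1)$.
- In (dS), on $(n-1,n]$ take $H=\operatorname{diag}(1,0)$ for odd $n$, $H=\operatorname{diag}(0,1)$ for even $n$, and $Q=W(n)H$. Then $Y(2k)=(-1)^k(u(2k+1),u(2k))^T$, and $Y^*HY=|u(n)|^2$ on $(n-1,n]$.

Let $T(x',x;z)$ be the transfer matrix from $x$ to $x'$. The flux of a solution satisfies
$$(\operatorname{Im}\overline{Y_1}Y_2)'=-y\,Y^*HY.\tag{2.1}$$
We use four standard facts.

**(F1)** For $z$ in a bounded set, $\|T(x',x;z)\|\le Ce^{C|x'-x|}$, and every solution obeys $|Y(x)|^2\le C\int_x^{x+3}Y^*HY$. (For (S), see [29].)

**(F2)** For $z\in\mathbb C_+$ there is a unique solution $\psi$ with $\psi(0)=(1,m_0(z))^T$ and $\int_0^\infty\psi^*H\psi<\infty$. The function $m_0$ is Herglotz, and $\Sigma(W)=\{E:0<\operatorname{Im}m_0(E+i0)<\infty\}$.

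**(F3)** If $u$ is the solution with $u(0)=(0,1)^T$ and $f$ has compact support, then
$$\int_{\mathbb R}\Big|\int f^THu(\cdot,E)\,dx\Big|^2\operatorname{Im}m_0(E+i0)\,dE\le\pi\int f^*Hf\,dx.$$
The same holds for $u(0)=(1,0)^T$, with $-1/m_0$ in place of $m_0$.

**(F4)** Almost every real $E$ at which all solutions are bounded lies in $\Sigma(W)$ [11, 3, 29].

By (F1), $\psi(x)\to0$ as $x\to\infty$. We set
$$w(x,z)=\operatorname{Im}\overline{\psi_1}\psi_2=y\int_x^\infty\psi^*H\psi>0,\qquad U=\log w.$$
Call a compact set $S$ *good* if $\operatorname{Im}m_0(E+i0)$ and $\operatorname{Im}(-1/m_0(E+i0))$ are bounded below on $S$ by a positive constant. Countably many good sets cover almost all of $\Sigma(W)$.

**Lemma 5** (Last–Simon [17]). *For any sequences $a_j<b_j$, we have $\liminf_j\|T(b_j,a_j;E)\|<\infty$ for a.e. $E\in\Sigma(W)$.*

*Proof.* Fix $E_0\in\mathbb R$, and let $M_x(E)=\int_x^{x+3}T(t,x;E_0)^TH(t)T(t,x;E)\,dt$. By (F1), $M_x(E)^{-1}$ is bounded uniformly in $x$ for $E$ in an interval around $E_0$. Apply (F3) to the entries of $M_x(E)T(x,0;E)$. This gives $\sup_x\int_S\|T(x,0;E)\|^2dE<\infty$ for good subsets $S$ of that interval. Conclude using $\|T(b,a)\|\le\|T(b,0)\|\,\|T(a,0)\|$, Cauchy–Schwarz and Fatou's lemma. ∎

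## 3. Growth of solutions

Let $\Gamma(E)=\{t+iy:|t-E|\le y\le1\}$, and let $P_z(s)=y/(\pi|s-z|^2)$ be the Poisson kernel. For a compact $K\subset\mathbb R$ of positive measure, with equilibrium measure $\nu$, put
$$g_K(z)=\int\log|z-s|\,d\nu(s)-\log\operatorname{cap}K.$$
This function is nonnegative, is positive and harmonic off $K$, and vanishes a.e. on $K$ [24]. It increases in $|y|$ and equals its Poisson integral in $\mathbb C_+$.

The derivative $\partial_yg_K(E+iy)=\pi\int P_{E+iy}\,d\nu$ is bounded in $y$ for a.e. $E$. Hence $g_K(E+iy)\le C_Ey$ for a.e. $E\in K$. For such $E$, Harnack's inequality and the Poisson formula give
$$g_K(z)\le C_E|z-E|,\qquad\int_{\mathbb R}\frac{g_K(s)}{(s-E)^2}\,ds<\infty.\tag{3.1}$$

**Lemma 6.** *Let $S\subset\mathbb R$ be compact. For $x$ in a subset of $[1,\infty)$, let $\mathcal F_x$ be a family of entire functions, and put $k_x=\sup_{F\in\mathcal F_x}|F|^2$. Suppose that, with constants independent of $x$,*

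1. *$\int_S|F|^2\le C$ for $F\in\mathcal F_x$;*
2. *$k_x\le e^{Cx}$ on each bounded subset of $\mathbb C$;*
3. *$k_x(t+iy)$ is nondecreasing in $y\ge0$.*

*Then for a.e. $E\in S$ there is $C_E$ such that $k_x(z)\le x\,e^{C_E(1+xy)}$ for all $x$ and all $z\in\Gamma(E)$.*

*Proof.* Let $\gamma>0$ be a small absolute constant, chosen below. By the Lebesgue density theorem, almost all of $S$ is covered by countably many compact sets $K\subset S$ of positive measure, each having a radius $h_0\in(0,1)$ with
$$|[E-h,E+h]\setminus S|\le\gamma h\qquad(E\in K,\ 0<h\le4h_0).\tag{3.2}$$
Fix such a $K$. By hypothesis 2 we may assume $\ell:=1/x\le h_0$. Put
$$d(t)=\operatorname{dist}(t,K),\qquad K^*=\{t\in\mathbb R:d(t)\le h_0\},\qquad\mathcal U=\log^+(k_x/x),$$
and let $\mathcal R=\{t+iy:\max(d(t),\ell)\le y\le2\}$.

*First estimate.* For $z=t+iy\in\mathcal R$,
$$\mathcal U(z)\le C(1+xy)+\int_{K^*\setminus S}\mathcal U\,P_z.\tag{3.3}$$
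If $y\ge h_0/4$, this follows from hypothesis 2. Otherwise, majorize the subharmonic function $\log^+(|F|^2/x)$ in the upper half-disc with centre $t$ and radius $h_0/2$. Its diameter lies in $K^*$. The arc has harmonic measure $O(y/h_0)$ and contributes at most $Cxy$. On the diameter, harmonic measure is at most $P_z\,ds$, so $S$ contributes at most $(\pi xy)^{-1}\int_S|F|^2\le C$. Taking the supremum over $F$ gives (3.3).

*Second estimate.* Put $h(s)=d(s)+\ell$ and $\Phi(s)=1+xg_K(s+i\ell)$. For $s\in K^*$, let $I_s$ be the open interval with centre $s$ and length $h(s)$. By (3.2), $|I_s\setminus S|\le2\gamma|I_s|$.

Since $\operatorname{dist}(s+i\ell,K)\ge h(s)/\sqrt2$, Harnack's inequality shows that $\Phi$ varies by at most an absolute factor on $I_s$. The same is true of $P_z$ for $z\in\mathcal R$, because $h$ is 1-Lipschitz and
$$|\partial_s\log P_z(s)|\le2/|s-z|\le6/h(s).$$
Cover $K^*$ by finitely many $I_s$ with overlap at most two. With an absolute constant $C_1$, we obtain
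$$\int_{K^*\setminus S}\Phi P_z\le C_1\gamma\int_{\mathbb R}\Phi P_z=C_1\gamma\,(1+xg_K(z+i\ell))\le2C_1\gamma\,(1+xg_K(z)).\tag{3.4}$$
The last step uses $y\ge\ell$ and the fact that $g_K(t+iy)/y$ decreases in $y$.

*Conclusion.* Let $\Theta=\sup_{K^*}\mathcal U/\Phi$, which is finite. Since $y\le Cg_K(z)$ on bounded subsets of $\mathbb C_+$, (3.3) and (3.4) give
$$\mathcal U(z)\le(C+2C_1\gamma\Theta)(1+xg_K(z)),\qquad z\in\mathcal R.\tag{3.5}$$
For $s\in K^*$, take $z=s+ih(s)\in\mathcal R$. The segment from $s+i\ell$ to $z$ has length $d(s)$ and distance at least $d(s)$ from $K$. As $|\nabla\log g_K|\le2/\operatorname{dist}(\cdot,K)$, we get $1+xg_K(z)\le e^2\Phi(s)$. Hypothesis 3 now yields
$$\Theta\le e^2(C+2C_1\gamma\Theta).$$
Choose $\gamma=1/(4e^2C_1)$. Then $\Theta$ is bounded independently of $x$.

For a.e. $E\in K$, (3.5) and (3.1) prove the assertion at points of $\Gamma(E)$ with $y\ge\ell$. Hypothesis 3 gives it for $y<\ell$. ∎

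**Proof of Theorem 3.** Let $u$ be either column of $T(\cdot,0;z)$. Let $\mathcal F_x$ consist of the functions $\int_0^xf^THu(\cdot,z)$ with $\int_0^xf^*Hf\le1$. Then $k_x=\int_0^xu^*Hu$. For a good set $S$, hypotheses 1 and 2 of Lemma 6 follow from (F3) and (F1).

To check hypothesis 3, let $a\ne0$ be a real vector. If $a^Tu(t,z)=0$ for a nonreal $z$, the flux vanishes at both $0$ and $t$. By (2.1), $Hu=0$ on $[0,t]$, so $u(t,\cdot)$ is constant. Hence the real entire function $a^Tu(t,\cdot)$, of exponential type, either vanishes identically or has only real zeros. By Hadamard's factorization, its modulus is nondecreasing in $y\ge0$. Since $u^*Hu$ is a sum of such squared moduli, hypothesis 3 holds.

Lemma 6 at $z=E$, together with (F1), proves the theorem. ∎

**Corollary 7.** *For a.e. $E\in\Sigma(W)$ there is $M$ such that, for all $z\in\Gamma(E)\cap\mathbb C_+$,*
$$|U(x,z)|\le M(1+xy)\qquad(x\ge0).\tag{3.6}$$

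*Proof.* The upper bound follows from $w\le\operatorname{Im}m_0$ and the a.e. existence of nontangential limits.

For the lower bound, take $u(0)=(0,1)^T$. Then $1=\psi^TJu\le|\psi||u|$. Integrating over $[x,x+1/y]$ and using Cauchy–Schwarz and (F1) gives
$$1/w(x,z)\le Cy\,k_{x+4/y}(z).\tag{3.7}$$
Now apply Lemma 6. ∎

## 4. Proof of Theorem 1

Tildes denote objects associated with $W+V$. In each model, $B=\tilde Q-Q$ satisfies
$$|a^TBb|\le\frac\lambda x\,(a^*Ha)^{1/2}(b^*Hb)^{1/2},\qquad a,b\in\mathbb C^2.\tag{4.1}$$

**Proposition 8.** *Let $\Omega$ be a Lipschitz Jordan domain with $\overline\Omega\subset\{0<y<1\}$, and let $\omega$ be its harmonic measure at $z_0$. Suppose that (3.6) holds on $\overline\Omega$. Then*
$$\int\log\operatorname{Im}\tilde m_0\,d\omega\ \ge\ \tilde U(3A/\operatorname{Im}z_0,\,z_0)-C,$$
*where $A$ and $C$ depend only on $M$ and $\lambda$.*

Throughout its proof, constants depend only on $M$ and $\lambda$.

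### 4.1. A calculus modulo bounded errors

Let $G_\Omega\ge0$ be the Green function of $\Omega$ with pole $z_0$, extended by zero, so that $\Delta G_\Omega=\omega-\delta_{z_0}$. With $z=t+iy$, define
$$\langle f\rangle=\iint f\,G_\Omega\,\frac{dt\,dy}{y^2}.$$
Write $f_1\equiv f_2$ if $|\langle f_1-f_2\rangle|\le C$.

**Lemma 9.** *There is an absolute constant $c_0$ such that, for $b\in C^2$ near $\overline\Omega$,*
$$\langle y^2\Delta b\rangle=\int b\,d\omega-b(z_0),\qquad|\langle y\nabla b\rangle|\le c_0\sup_\Omega|b|.$$

*Proof.* The identity is Green's formula. For the inequality, put $G(z,\zeta)=\frac1{2\pi}\log\big|\frac{z-\bar\zeta}{z-\zeta}\big|$. Then
$$G_\Omega=G(\cdot,z_0)-\int G(\cdot,\zeta)\,d\omega(\zeta).$$
By translation and dilation, $\iint_{\mathbb C_+}|\nabla_z(G(z,\zeta)/y)|$ is independent of $\zeta$. It is finite: at $\zeta=i$ the integrand is smooth up to $\mathbb R$, is $O(|z-i|^{-1})$ near $i$, and is $O(|z|^{-3})$ at infinity. Thus $\|\nabla(G_\Omega/y)\|_{L^1}\le c_0$. Integrate by parts. ∎

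For a weight $\chi(s)$, $s>0$, put $\dot\chi=s\chi'$ and
$$N_\chi[f](z)=\int_0^\infty\chi(xy)f(x,z)\,\frac{dx}x.$$
We write $s\chi$ for the weight $s\mapsto s\chi(s)$, and $\bar\partial=\frac12(\partial_t+i\partial_y)$. Integration by parts in $x$ and differentiation in $z$ give
$$N_{\dot\chi}[f]=-N_\chi[x\partial_xf],\tag{4.2}$$
$$y\partial_yN_\chi[f]=N_{\dot\chi}[f]+N_\chi[y\partial_yf],\qquad y\bar\partial N_\chi[f]=\tfrac i2N_{\dot\chi}[f]+N_\chi[y\bar\partial f],\tag{4.3}$$
$$y^2\Delta N_\chi[f]=N_\chi[y^2\Delta f]-N_{\dot\chi+\ddot\chi}[f]+2y\partial_yN_{\dot\chi}[f].\tag{4.4}$$
The boundary terms in (4.2) vanish in each use below.

### 4.2. The background

Define the following functions of $(x,z)$:
$$m=\frac{\psi_2}{\psi_1},\qquad p=\operatorname{Im}m,\qquad e=\binom1m,\qquad\tau=\frac{e^*He}p,\qquad\varepsilon=\frac{y|\partial_zm|}p.$$
Here $w=|\psi_1|^2p$, and $\varepsilon\le1$ by the Schwarz–Pick lemma. By (2.1) and the harmonicity of $p$ and $\log|\psi_1|$,
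$$\partial_xU=-y\tau,\qquad y^2\Delta U=y^2\Delta\log p=-\varepsilon^2.\tag{4.5}$$
The function $\tau$ is $1/\operatorname{Im}m$, or $1/\operatorname{Im}(-1/m)$, or their sum. Since $\varepsilon$ is unchanged under $m\mapsto-1/m$, we have $y^2\Delta\tau=2\varepsilon^2\tau$. With (4.5), this gives
$$\partial_x\varepsilon^2=y^2\Delta(y\tau)=2y\tau\varepsilon^2+2y^2\partial_y\tau.\tag{4.6}$$

By (3.6), $y\int_0^x\tau\le2M(1+xy)$ on $\overline\Omega$. Summing over dyadic ranges of $xy$ shows that
$$N_{|\chi|}[\tau]\le C\ \text{ on }\overline\Omega\quad\text{whenever }|\chi(s)|\le\min(s,s^{-1/2}).\tag{4.7}$$

By (3.7) and (F1), both $|U|$ and $\int_0^x\tau$ are $O(1+x)$ locally uniformly in $z$. Also $|\nabla^k\tau|\le C_k\tau/y^k$, since $\tau$ is a sum of reciprocals of positive harmonic functions. These bounds, and (4.8) and (4.12) below, justify all our differentiations under the integral sign.

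**Step 1.** *For $\phi(s)=s(1+s)^{-5/2}$, we have $\langle N_\phi[\varepsilon^2]+N_{s\phi}[\tau\varepsilon^2]\rangle\le C$.*

The functions $N_\phi[U]$, $N_{\dot\phi}[U]$ and $N_{s\phi}[\tau]$ are bounded on $\overline\Omega$. Lemma 9 and (4.2)–(4.6) therefore give
$$\begin{aligned}
-N_\phi[\varepsilon^2]&\equiv N_{\dot\phi+\ddot\phi}[U]=N_{(s\phi)^{\textstyle\cdot}}[\tau]\\
&\equiv-N_\phi[xy^2\partial_y\tau]=\tfrac12N_{\dot\phi}[\varepsilon^2]+N_{s\phi}[\tau\varepsilon^2].
\end{aligned}$$
Since $\dot\phi\ge-\frac32\phi$, we have $\phi+\frac12\dot\phi\ge\frac14\phi$. This proves Step 1.

### 4.3. Comparing the two operators

Put
$$\beta=\frac{\tilde m-m}p,\qquad r=\frac{|\tilde m-m|}{\sqrt{p\tilde p}}=\frac{|\psi^TJ\tilde\psi|}{\sqrt{w\tilde w}}.$$
The Wronskian $\psi^TJ\tilde\psi$ tends to zero at infinity and has derivative $\psi^TB\tilde\psi$. Hence (4.1) and Cauchy–Schwarz give
$$r\le\frac\lambda{xy},\tag{4.8}$$
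while differentiation gives
$$\partial_xr^2=y(\tau+\tilde\tau)r^2+2\operatorname{Re}\frac{\beta\,\overline{e^TB\tilde e}}{\tilde p}.\tag{4.9}$$

From now on we work in the region $xy\ge A$, where $A$ is a large absolute multiple of $1+\lambda$. We have
$$\tilde p=p(1+\operatorname{Im}\beta),\qquad\tilde e=e+\frac\beta{2i}(e-\bar e).$$
Thus $r^2=|\beta|^2/(1+\operatorname{Im}\beta)$. By (4.8), $|\beta|\le1/2$, and $|\beta|$ is comparable to $r$.

For a real symmetric matrix $X$, define $f_X=\beta\,\bar e^TX\bar e/p$. Expanding in $\beta$, with absolute error constants,
$$\log(\tilde p/p)=\operatorname{Im}\beta+O(r^2),\qquad\tilde\tau-\tau=-\operatorname{Im}f_H+O(r^2\tau).\tag{4.10}$$
Likewise, the fraction in (4.9) equals $f_B+O(r^2\tau\lambda/x)$. Since $\lambda/x\le\lambda y/A$, our choice of $A$ gives
$$\partial_xr^2\ge\tfrac12y\tau r^2+2\operatorname{Re}f_B.\tag{4.11}$$

The functions $\beta$ and $f_X$ are nearly holomorphic. Indeed, $\tilde m-m$ is holomorphic, $f_X=(\tilde m-m)(\bar e/p)^TX(\bar e/p)$, and
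$$\bar\partial\frac1p=\frac{\overline{\partial_zm}}{2ip^2},\qquad\bar\partial\frac{\bar e}p=\frac{\overline{\partial_zm}}{2ip^2}\,e.$$
Therefore
$$|y\bar\partial\beta|\le Cr\varepsilon,\qquad|f_H|+|xf_B|\le Cr\tau,\qquad|y\bar\partial f_H|+|xy\bar\partial f_B|\le Cr\varepsilon\tau.\tag{4.12}$$

Fix a smooth nondecreasing $\kappa$ with $\kappa=0$ on $(0,A]$, $\kappa=1$ on $[4A,\infty)$, and $\kappa'>0$ on $(A,4A)$.

**Step 2.** *The function $\mathcal E=N_{\dot\kappa}[r^2]+\frac12N_{s\kappa}[\tau r^2]$ satisfies $\langle\mathcal E\rangle\le C$.*

By (4.7) and (4.8), $\mathcal E$ is bounded on $\overline\Omega$, so $\langle\mathcal E\rangle$ is finite. Multiply (4.11) by $\kappa(xy)$ and integrate in $x$. This gives
$$\mathcal E\le-2\operatorname{Re}N_\kappa[xf_B].$$

Let $\kappa_1(s)=\int_0^s\kappa(\sigma)\,d\sigma/\sigma$. Then $\dot\kappa_1=\kappa$ and $\kappa_1\le\kappa\log^+(s/A)$. By (4.7), (4.8) and (4.12), $N_{\kappa_1}[xf_B]$ is bounded on $\overline\Omega$. So (4.3) and Lemma 9 give
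$$N_\kappa[xf_B]\equiv2iN_{\kappa_1}[xy\bar\partial f_B].$$
Consequently $\langle\mathcal E\rangle\le C+C\langle N_{\kappa_1}[r\varepsilon\tau]\rangle$. Since $(\log^+(s/A))^2/s\le Cs\phi(s)$, we have
$$C\kappa_1r\varepsilon\le\tfrac14s\kappa\,r^2+C's\phi\,\varepsilon^2.$$
Step 1 now yields $\langle\mathcal E\rangle\le C+\frac12\langle\mathcal E\rangle$, which proves Step 2.

**Step 3: the sum rule.** Fix a smooth $\eta\ge0$ supported in $[2A,3A]$, with $\int\eta(s)\,ds/s=1$. Let $Z=\tilde U-U$. By (4.5),
$$\Delta Z=\Delta\log(\tilde p/p),\qquad\partial_xZ=-y(\tilde\tau-\tau).$$
The function $\log(\tilde p/p)$ is bounded for $xy\ge A$. By (4.7) and (4.10), $N_{\dot\eta}[Z]=N_{s\eta}[\tilde\tau-\tau]$ is bounded on $\overline\Omega$. Apply (4.4) first to $Z$ and then to $\log(\tilde p/p)$. Lemma 9 gives
$$y^2\Delta N_\eta[Z]\equiv N_{\dot\eta+\ddot\eta}[\log(\tilde p/p)]-N_{(s\eta)^{\textstyle\cdot}}[\tilde\tau-\tau].\tag{4.13}$$

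Put $\mathcal E_1=N_{1_{[2A,3A]}}[(r^2+\varepsilon^2)(1+\tau)]$. Steps 1 and 2 show that $\langle\mathcal E_1\rangle\le C$. By (4.10), the right side of (4.13) is
$$\operatorname{Im}\big(N_{\dot\eta+\ddot\eta}[\beta]+N_{(s\eta)^{\textstyle\cdot}}[f_H]\big)+O(\mathcal E_1).$$
Both $N_{\eta+\dot\eta}[\beta]$ and $N_{s\eta}[f_H]$ are bounded. By (4.3), Lemma 9 and (4.12),
$$N_{\dot\eta+\ddot\eta}[\beta]+N_{(s\eta)^{\textstyle\cdot}}[f_H]\equiv2iN_{\eta+\dot\eta}[y\bar\partial\beta]+2iN_{s\eta}[y\bar\partial f_H]=O(\mathcal E_1).$$
Hence $y^2\Delta N_\eta[Z]\equiv0$. As $N_\eta[U]$ is bounded on $\overline\Omega$, Lemma 9 turns this into
$$\Big|\int N_\eta[\tilde U]\,d\omega-N_\eta[\tilde U](z_0)\Big|\le C.$$
Finally, $\tilde U$ is nonincreasing in $x$, so
$$\tilde U(3A/y,z)\le N_\eta[\tilde U](z)\le\log\operatorname{Im}\tilde m_0(z).$$
This proves Proposition 8. ∎

### 4.4. Conclusion

For fixed $M$, the set of $E$ satisfying the conclusion of Corollary 7 is closed. So almost all of $\Sigma(W)$ is covered by countably many compact sets $K$ of diameter less than $1$, on each of which a single $M$ works.

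For such a $K$, let
$$\Omega_0=\{t+iy:\operatorname{dist}(t,K)<y<1/2\},$$
and let $\omega_0$ be its harmonic measure at a point $z_0$. Apply Proposition 8 to $\Omega_0+ih$ with pole $z_0+ih$, for $0<h<1/4$. Since $\log|\tilde m_0+i|$ is harmonic,
$$\sup_{0<h<1/4}\int\log\frac{|\tilde m_0(\zeta+ih)+i|^2}{\operatorname{Im}\tilde m_0(\zeta+ih)}\,d\omega_0(\zeta)<\infty.$$
The integrand is positive. By Fatou's lemma, its $\liminf$ as $h\downarrow0$ is finite $\omega_0$-a.e.

By the F. and M. Riesz theorem, harmonic measure and arclength on a rectifiable Jordan curve have the same null sets. Since $K\subset\partial\Omega_0$, it follows that $\operatorname{Im}\tilde m_0(E+i0)>0$ for a.e. $E\in K$. Thus $\Sigma(W)\subset\Sigma(W+V)$. Exchanging the two operators proves Theorem 1. ∎

## 5. Proof of Theorem 2

In this section potentials are scalar. They enter $Q$ multiplied by $B_0$, where $B_0=H$ in (dS) and (S), and $B_0=\operatorname{diag}(1,-1)$ in (D).

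### 5.1. One array of scatterers

Fix a background $P$ of period $q$, of one of the following kinds:

- in (dS), any periodic potential, with $q$ even;
- in (S), $P=0$ and $q=2$;
- in (D), a nonzero constant, with $q=2$.

Let $A(E,t)$ be the transfer matrix over $[0,q]$ for $P+t$. Fix a compact set $S\subset\{E:|\operatorname{tr}A(E,0)|<2\}$ of positive measure. Constants in this subsection may depend on $P$ and $S$.

Near $S\times\{0\}$, write $A=XR_\theta X^{-1}$. Here $R_\theta$ is a rotation, $X\in SL_2(\mathbb R)$ is positive definite, and both depend smoothly on $(E,t)$. Unless indicated otherwise, we evaluate at $t=0$.

Floquet theory gives $\partial_E\theta\ne0$. Also $\partial_t\theta\ne0$: in (dS) and (S) it equals $-\partial_E\theta$, and in (D) we have $\theta=\pm2\sqrt{E^2-(P+t)^2}$.

For small $\gamma>0$, write the transfer matrix over $[0,q]$ for $P+\gamma1_{(0,1]}$ as $XR_\theta D_\gamma X^{-1}$. We claim that, uniformly on $S$,
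$$\|D_\gamma-I\|\le C\gamma,\qquad\log\|D_\gamma\|\ge c\gamma.\tag{5.1}$$
Variation of constants gives
$$D_\gamma=I-\gamma JM+O(\gamma^2),\qquad M=\int_0^1(TX)^TB_0TX\,dx,$$
where $T=T(x,0;E)$ belongs to $P$. Then $D_\gamma^TD_\gamma=I-\gamma(JM-MJ)+O(\gamma^2)$. So it suffices to show that the symmetric matrix $M$ is not scalar.

If it were, the Floquet solution $\varphi=TX(1,i)^T$ would satisfy $\int_0^1\varphi^TB_0\varphi=0$. In (dS), this integral is $\varphi_1(0)^2\ne0$. In (S) and (D), $\varphi(x)=e^{ikx}\varphi(0)$ with $|\cos2k|<1$, so $\int_0^1e^{2ikx}dx\ne0$. Moreover $\varphi(0)^TB_0\varphi(0)\ne0$, because $\varphi_2/\varphi_1$ is not real. This proves (5.1).

For an integer $L\ge1$, define
$$P^{\gamma,L}=P+\gamma\sum_n1_{(nqL,\,nqL+1]}.$$
Its transfer matrix over one *cell* $(0,qL]$ is $XR_{L\theta}D_\gamma X^{-1}$.

**Lemma 10.** *For small $\gamma$ and every $L$, there is $Z\subset S$ with $|Z|\le C\sqrt\gamma$ such that, for $E\in S\setminus Z$,*
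$$R_{L\theta}D_\gamma=YRY^{-1},\qquad\|Y-I\|\le C\sqrt\gamma.$$
*Here $Y\in SL_2(\mathbb R)$, $R\ne\pm I$ is a rotation, and $C$ is independent of $L$.*

*Proof.* Take $Z=\{E\in S:|\sin L\theta|<\sqrt\gamma\}$. The measure bound follows from $\partial_E\theta\ne0$.

In the disc model, the matrix acts by $\zeta\mapsto(a\zeta+b)/(\bar b\zeta+\bar a)$, with $|a|^2-|b|^2=1$. Off $Z$, we have $|b|\le C\gamma$ and $|\operatorname{Im}a|\ge\sqrt\gamma/2$. Hence $|\operatorname{Re}a|<1$, and the map is elliptic. Its fixed point in the disc solves $\bar b\zeta^2-2i(\operatorname{Im}a)\zeta-b=0$. Thus $|\zeta|\le|b|/|\operatorname{Im}a|\le C\sqrt\gamma$, which gives $Y$. ∎

**Lemma 11.** *Given $\delta>0$, there is $N_0$ with the following property. For each small $\gamma$ and $N=\lceil N_0\gamma^{-2}\rceil$, there is $\Xi$ such that for all large $L$ we can find a nonincreasing function*
$$V:(0,NqL]\to(0,\Xi/L],$$
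*constant on cells, for which the transfer matrix of $P^{\gamma,L}+V$ over $[0,NqL]$ has norm greater than $1/\delta$ on $S$, outside a set of measure at most $\delta$.*

*Proof.* First let $\alpha_1,\dots,\alpha_N$ be independent uniform angles, and put
$$\Pi(\alpha)=R_{\alpha_N}D_\gamma\cdots R_{\alpha_1}D_\gamma.$$
For a unit vector $u$, $\log|\Pi u|$ equals $\log|D_\gamma u|$ plus a sum of $N-1$ independent copies of $\log|D_\gamma R_\alpha u|$. By (5.1), these variables are $O(\gamma)$ and have mean
$$\log\frac{\|D_\gamma\|+\|D_\gamma\|^{-1}}2\ge c\gamma^2.$$
Their sum has mean at least $cN_0$ and variance at most $CN_0$. By Chebyshev's inequality, for large $N_0$ and each $E\in S$, we have $\|X\Pi X^{-1}\|>2/\delta$ with probability at least $1-\delta/(2|S|)$.

Now choose independent $\xi_l$, uniform on $[(N+1-l)\Lambda,(N+2-l)\Lambda]$, and set $V=\xi_l/L$ on the $l$-th cell. This $V$ is positive, nonincreasing, and bounded by $\Xi/L$, where $\Xi=(N+1)\Lambda$.

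Modulo $2\pi$, the angles $\alpha_l=L\theta+\xi_l\partial_t\theta$ have a joint law within total variation distance $CN/\Lambda$ of the uniform law. Fix $\Lambda$ so that this is at most $\delta/(2|S|)$.

We have $L\theta(E,\xi_l/L)=\alpha_l+O(1/L)$. Therefore, as $L\to\infty$, the transfer matrix over all $N$ cells is $X\Pi(\alpha)X^{-1}+o(1)$, uniformly in $E\in S$ and $\xi$. For large $L$, the expected measure of the exceptional set is thus at most $\delta$. Choose a realization achieving this bound. ∎

We also need the following consequence of the hypothesis on $v$:
$$\text{for fixed }a\ge0\text{ and }c,\Xi>0,\text{ there are arbitrarily large }L\text{ with }\Xi/L\le v(a+cL).\tag{5.2}$$
To see this, choose $x$ with $xv(x)$ large and take $L=\lfloor(x-a)/c\rfloor$.

### 5.2. Proof of (a)

Let $P_j=0$ in (dS) and (S), and $P_j=2^{-j}$ in (D), with $q=2$. Choose sets $S_j$ as above with
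$$|(\Sigma(0)\cap[-j,j])\setminus S_j|\le2^{2-j}.$$
Apply Lemma 11 with $\delta=2^{-j}$. Choose $\gamma_j\le2^{-j}$ so small that both bounds in Lemma 10 are at most $2^{-j}$ and $N_j\gamma_j^{2+1/j}\le2^{-j}$. This fixes $N_j$ and $\Xi_j$.

Let $a_1=0$ and $a_{j+1}=a_j+2N_jL_j$. On $(a_j,a_{j+1}]$, let $W$ be the translate of $P_j^{\gamma_j,L_j}$, and let $V$ be the translate of the function from Lemma 11. By (5.2), we can choose $L_j$ so that $\Xi_j/L_j$ is at most $v(a_{j+1})$, at most $2^{-j}$, and at most all previous values of $V$. Then $W$ and $V$ have the stated size and monotonicity properties.

By Borel–Cantelli, almost every $E\in\Sigma(0)$ lies in $S_j$ and avoids both exceptional sets for all large $j$. Fix such an $E\ne0$.

For $W$, the transfer matrix over any whole number of cells of block $j$ is a rotation conjugated by $X_jY_j$. In (dS) and (S), $X_j$ is independent of $j$. In (D), $X_j=I+O(2^{-j})$. Hence
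$$\prod_j\|(X_{j+1}Y_{j+1})^{-1}X_jY_j\|<\infty,$$
where the product runs over large $j$. Transfer matrices within a cell are uniformly bounded, since a cell contains just one bump over the background $P_j$. So all solutions are bounded, and (F4) gives $\Sigma(0)\subset\Sigma(W)$.

For $W+V$, we have $\|T(a_{j+1},a_j;E)\|>2^j$ for all large $j$. By Lemma 5, $\Sigma(W+V)\cap\Sigma(0)$ is null.

Both potentials tend to zero, so both operators have the essential spectrum of $\mathcal L_0$, which is $\Sigma(0)$. This proves (a). ∎

### 5.3. Proof of (b)

We use successive periodic approximation, as in Avron–Simon [2]. Start with $W_0=0$ and $q_0=2$. We construct
$$W_j=W_{j-1}^{\gamma_j,L_j}\ \text{ on }\mathbb Z,\qquad q_j=q_{j-1}L_j.$$
Let $\sigma_j$ be the spectrum of the whole-line operator with potential $W_j$, and let $\mu_{j,n}$ be the spectral measure of $\delta_n$. This measure is a.c. Its density on the bands is $|\varphi_j(n)|^2/(2\pi)$, where $\varphi_j$ is a scalar Floquet solution of flux one.

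At stage $j$, take $P=W_{j-1}$. Choose $S_j$ so that $|\sigma_{j-1}\setminus S_j|\le2^{-j}$ and $\mu_{j-1,n}(S_j)\ge1-2^{-j}$ for all $n$. By periodicity, these are finitely many conditions.

By Lemma 10 and (5.1), for $E\in S_j\setminus Z$ and $1\le n\le q_j$,
$$\varphi_j(n)=a\,\varphi_{j-1}(n)+b\,\overline{\varphi_{j-1}(n)},\qquad|a-1|+|b|\le C_j\sqrt{\gamma_j}.$$
So on $S_j\setminus Z$, the density of $\mu_{j,n}$ is at least $1-C_j\sqrt{\gamma_j}$ times that of $\mu_{j-1,n}$. The latter density is bounded on $S_j$, and both measures have mass one. Thus, for small $\gamma_j$ and *every* $L_j$,
$$\|\mu_{j,n}-\mu_{j-1,n}\|\le2^{2-j}\qquad\text{for all }n.\tag{5.3}$$

Apply Lemma 11 with $\delta=2^{-j}$ to define $V$ on $(a_j,b_j]=(q_j,(N_j+1)q_j]$. Put $b_0=0$. By (5.2), choose $L_j$ so that $a_j>b_{j-1}$ and $\Xi_j/L_j$ is at most $v(b_j)$, at most $2^{-j}$, and at most all previous values of $V$. Set $V=\Xi_j/L_j$ on $(b_{j-1},a_j]$.

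Require all later $\gamma_k$ to be so small that the uniform limit $W=\lim W_k$ has two further properties:

- $|\sigma(\mathcal L_W)\setminus\sigma_j|\le2^{-j}$;
- for $E\in S_j$, the transfer matrices over $[a_j,b_j]$ for $W+V$ and $W_j+V$ differ in norm by at most $1$.

The potential $W$ is limit-periodic. By (5.3), the spectral measure of every $\delta_n$ for $\mathcal L_W$ is a total variation limit of a.c. measures. Hence $\mathcal L_W$ has purely a.c. spectrum.

By Borel–Cantelli, for a.e. $E\in\sigma(\mathcal L_W)$ the transfer matrices for $W+V$ satisfy $\|T(b_j,a_j;E)\|\to\infty$. Since $V\to0$, the essential spectrum of the half-line operator with potential $W+V$ lies in $\sigma(\mathcal L_W)$. By Lemma 5, that operator has no a.c. spectrum.

Finally, $W(n+1)$ is an even function of $n$. The whole-line operator with potential $W(n+1)+V(|n|+1)$ is therefore a finite rank perturbation of a direct sum of two half-line operators without a.c. spectrum. This proves (b). ∎

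## 6. Proof of Theorem 4

Totik proved that $\limsup n\lambda_n\le\mu'/\rho$ a.e. on any interval contained in the support [30]; see also [26, §5.11]. Put $k_n=\sum_{j<n}|p_j|^2$. It remains to show that
$$\limsup_n k_n(t)/n\le\rho(t)/\mu'(t)$$
for a.e. $t\in(a,b)$ with $\mu'(t)>0$. We rescale to entire functions, following Lubinsky [18].

Apply Lemma 6 to the polynomials of degree less than $n$ with $L^2(\mu)$ norm at most one, on compact sets $S$ where $\mu'$ is bounded below. Hypotheses 2 and 3 hold because the zeros of the $p_j$ are real and bounded, and their leading coefficients grow at most exponentially. Thus almost all of $\{\mu'>0\}\cap(a,b)$ is covered by countably many compact sets $K\subset(a,b)$ of positive measure on which $k_n\le M^2n$ for all $n$, with $M=M(K)$.

Fix such a $K$, and a Lebesgue point $t\in K$ of $\mu'$ at which $\mu'(t)>0$ and (3.1) holds. Put
$$F_n(z)=\frac{\sum_{j<n}p_j(t)p_j(z)}{\sqrt{nk_n(t)}},\qquad f_n(z)=F_n(t+z/n).$$
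Then $|F_n|^2\le k_n/n$, $\ \int|F_n|^2d\mu=1/n$, and $f_n(0)^2=k_n(t)/n$.

Since $|F_n|\le M$ on $K$, the Bernstein–Walsh inequality [24] gives $|F_n|\le Me^{ng_K}$. By (3.1), $|f_n(z)|\le Me^{C|z|}$. So $(f_n)$ is a normal family. Let $f$ be any subsequential limit. Since $t$ is a Lebesgue point,
$$\mu'(t)\int_{\mathbb R}|f|^2\le1.\tag{6.1}$$

Regularity implies $\limsup|p_n(s)|^{1/n}\le e^{g_{\mathsf E}(s)}$ for every $s$ [27, Ch. 3]. Hence the functions
$$h_n=\Big(\frac1n\log\frac{|F_n|}M-g_{\mathsf E}\Big)^+$$
tend to zero pointwise on $\mathbb R$. They are also bounded by $g_K$. For fixed $z\in\mathbb C_+$, the Poisson inequality for $\log|F_n|$ gives
$$\log\frac{|f_n(z)|}M\le n\,g_{\mathsf E}(t+z/n)+C(z)\int_{\mathbb R}\frac{h_n(s)}{(s-t)^2}\,ds.$$
The integral tends to zero by (3.1) and dominated convergence. The first term tends to $\pi\rho(t)\operatorname{Im}z$, since $g_{\mathsf E}$ vanishes on $(a,b)$ with normal derivative $\pi\rho$. As $f$ is real on $\mathbb R$, we obtain
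$$|f(z)|\le Me^{\pi\rho(t)|\operatorname{Im}z|}.$$
The Paley–Wiener theorem and (6.1) now give
$$|f(0)|^2\le\rho(t)\int_{\mathbb R}|f|^2\le\rho(t)/\mu'(t).$$
This holds for every subsequential limit, which proves the theorem. ∎
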